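\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\src}{\mathsf{in}}
\newcommand{\snk}{\mathsf{out}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}

\title{Additive Spanner Lower Bounds with Overlapping Critical Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear-size additive spanners can be forced to have error larger than $n^{1/4}$. For every $\eps>0$ we give $n$-node graphs in which every subgraph with $O(n)$ edges, or even $n^{1+o(1)}$ edges, increases some distance by $\Omega(n^{42/167-\eps})$, where $42/167>0.251$. The previous lower bound was $\Omega(n^{3/17})$, where $3/17<0.177$ [Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu, ICALP '24]. The proof is an obstacle product whose critical paths may travel through many inner graphs together. Two paths are separated only as often as is needed to make switching between them unprofitable. As a consequence, linear-size spanners need polynomially more additive error than linear-size emulators.
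\end{abstract}

\section{Introduction}

A spanner replaces a graph by a sparse subgraph with roughly the same distances. Since even a spanning tree has $n-1$ edges, the strongest compression one can ask for is a spanner with $O(n)$ edges. This paper concerns the error that such a spanner must incur. Input graphs are undirected and unweighted.

\begin{definition}[Additive Spanners]
A spanning subgraph $H$ of $G$ is a spanner with \emph{additive error} $\beta$ if $\dist_H(s,t)\le \dist_G(s,t)+\beta$ for every pair of nodes $s,t$.
\end{definition}

If error is measured multiplicatively, the best stretch for $O(n)$ edges is $\Theta(\log n)$ \cite{ADDJS93}. The best additive error is polynomial in $n$ \cite{AB17}, and its exponent is unknown. Table~\ref{tbl:prior} lists the earlier bounds. The strongest previous lower bound that we know of is $\Omega(n^{3/17})$, due to Bodwin, Hoppenworth, Vassilevska Williams, Wein, and Xu \cite{BHVWX24}. We raise the exponent above $1/4$.

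\begin{theorem}[Main Result]\label{thm:main}
For every $\eps>0$ there are $\delta>0$ and an infinite family of $n$-node graphs on which every spanner with at most $n^{1+\delta}$ edges has additive error at least $n^{42/167-\eps}$. In particular, spanners with $O(n)$ edges require additive error $\Omega(n^{0.251})$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|lc|lc|}
\hline
\multicolumn{2}{|c|}{Upper Bound} & \multicolumn{2}{c|}{Lower Bound}\\
\hline
 & & $\Omega(\log n)$ & \cite{Woo06}\\
$\widetilde O(n^{9/16})$ & \cite{Pet09} & $\Omega(n^{1/22})$ & \cite{AB17}\\
$\widetilde O(n^{1/2})$ & \cite{BV15} & $\Omega(n^{1/11})$ & \cite{HP21,Lu19}\\
$O(n^{3/7+\eps})$ & \cite{BV21} & $\Omega(n^{2/21})$ & \cite{LVWX22}\\
$O(n^{0.403})$ & \cite{TZ23} & $\Omega(n^{1/7})$ & \cite{BH22}\\
 & & $\Omega(n^{3/17})$ & \cite{BHVWX24}\\
 & & $\Omega(n^{42/167-\eps})$ & this paper\\
\hline
\end{tabular}
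\caption{Additive error of spanners of linear or near-linear size.}
\label{tbl:prior}
\end{table}

\subsection{Our Contribution and Next Steps}

The program of \cite{BH22,BHVWX24} seeks tight bounds by matching features of the lower bound graphs to steps of the spanner algorithms. In \cite{BHVWX24} the \emph{inner graphs} were brought to the right size: for error $\beta$, they have about $\beta^{4/3}$ nodes and $\beta^{1/3}$ terminals. The \emph{outer graph} was identified there as the main remaining source of loss.

We keep these inner graph dimensions and make two changes. First, the outer graph is smaller, and its critical paths overlap. Second, a damaged inner graph now costs a path about $\beta^{4/21}$ extra edges, where earlier arguments charged a constant. A critical path therefore needs far fewer inner graphs to accumulate error $\beta$.

We do not determine the optimal exponent. It lies between $42/167$ and $0.403$, and we have no reason to believe that $42/167$ is the answer. As in the earlier work, the outer graph is governed by the number of vertices of a convex lattice polytope. A much larger improvement may need better lower bounds for unweighted distance preservers, whose optimal size is also open; see \cite{CCTY26} for recent upper bounds.

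\subsection{Additional Results}

An \emph{emulator} of $G$ with additive error $\beta$ is a weighted graph $H$ on the same nodes, not necessarily a subgraph, with $\dist_G\le\dist_H\le\dist_G+\beta$. Hoppenworth \cite{Hop24} proved that every $n$-node graph has an emulator with $O(n)$ edges and additive error $O(n^{0.191})$. Since $3/17<0.191$, the earlier lower bounds left open whether spanners can do equally well. Theorem~\ref{thm:main} shows that they cannot.

\begin{corollary}
There is an infinite family of $n$-node graphs that have $O(n)$-size emulators with additive error $O(n^{0.191})$, but whose $O(n)$-size spanners all have additive error $\Omega(n^{0.251})$.
\end{corollary}

\section{Technical Overview}

This section is informal. Sizes are written as powers of a parameter $q$, ignoring factors $q^{\eps}$.

\subsection{The obstacle product framework}

The obstacle product of Abboud and Bodwin \cite{AB17} starts from an outer graph with many unique shortest paths, called \emph{critical paths}. Each node becomes a dense inner graph, and each edge becomes a path of length about $\beta$. We call such subdivided edges \emph{wires}. A sparse subgraph damages some critical path in many of its inner graphs. A replacement path must either pay for a detour in each of them, or change its outer route and pay $\beta$.

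Wires are sparse, so they must not outweigh the inner graphs. Following \cite{BHVWX24}, we use inner graphs with $q^{28}$ nodes, $q^{14}$ critical paths and only $q^7$ terminals. This allows $\beta=q^{21}$.

\subsection{The outer graph: overlapping paths and parametric shortest paths}

We index the critical paths through an inner graph by a \emph{class} $c$ and a \emph{position} $z$. Both are vectors of digits, with $q^7$ possible values each. Paths of different classes go to different inner graphs immediately. Paths of the same class stay together for a while, so a spanner could keep one of them and let the others borrow it. This helps the spanner only if the paths stay together long enough to recoup the cost of switching. We arrange that changing coordinate $i$ of $z$ costs $P_i$ times the error of one inner graph. It then suffices to separate paths that differ in coordinate $i$ once every $P_i$ inner graphs.

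Overlapping critical paths were used for hopsets and shortcut sets by Bodwin and Hoppenworth \cite{BH23}. Vassilevska Williams, Xu, and Xu \cite{VXX24} separated such paths on a digit-reversal schedule. Here the schedule must also be matched to the switching costs, and a stage that tests one digit must test all the cheaper digits with it.

A critical path minimizes $\sum(y-\theta x)$ for its own real parameter $\theta$, where $(x,y)$ are integer labels on the outer edges. The paths at a terminal have $q^7$ different classes, but we can afford very few wires per terminal. We resolve this with a small \emph{decoder} graph whose optimal path spells out the digits of $\theta$. Its recursion is a variant of the parametric shortest path lower bounds of Carstensen \cite{Car83} and Mulmuley and Shah \cite{MS01} (see also \cite{GR19}). We need nearly optimal bounds on the labels, so we prove our version from scratch. Finally, each node of the product records $\sum x$ and the residue of $\sum y$ modulo $Q\approx q^{14}$. A suboptimal outer route with the correct endpoints is then suboptimal by at least $Q$.

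\subsection{The inner graph and the final count}

The inner graph is itself a product with overlapping paths. It consists of $q^7\times q^7$ copies of a Coppersmith--Elkin graph \cite{CE06} on $q^{14}$ nodes, and a critical path that is damaged in most of its copies loses $q^4$. Its analysis charges each step against a linear measure of progress, in the spirit of \cite{BH22}.

We therefore need $k=q^{21}/q^4=q^{17}$ stages. Each stage has one inner graph for each of $kq^{7.5}$ values of $\sum x$ and each of $q^{14}$ residues. In total
\[
n\approx k\cdot kq^{7.5}\cdot q^{14}\cdot q^{28}=q^{83.5},\qquad \beta\approx q^{21}\approx n^{42/167}.
\]

\section{Preliminaries}

Fix an integer $J\ge 6$. Let $K$ be an integer that is sufficiently large in terms of $J$, and put
\[
R=8K,\qquad q=R^J,\qquad D=7J+1,\qquad k=q^{17},\qquad w=q^7/R^{21}.
\]
We use the following conventions.
\begin{itemize}
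\item $[m]=\{0,\dots,m-1\}$. Vectors in $\mathbb Z^D$ have coordinates $0,\dots,7J$. Paths are simple.
\item Constants in $O,\Omega,\Theta$ may depend on $J$. We write $X\lesssim Y$, or $Y\gtrsim X$, if $X\le R^CY$ for an \emph{absolute} constant $C$. Since $K$ is large, this absorbs factors that depend only on $J$.
\item The \emph{middle} coordinates are $\cM=\{J,\dots,5J-1\}$. The \emph{period} of coordinate $i$ is
\[
P_i=R^{2i}/q^2\quad(i\in\cM),\qquad P_i=q^3R^i\quad(i\notin\cM).
\]
Periods are powers of $R$ between $P_J=1$ and $P_{7J}=q^{10}$, so they divide $k$.
\end{itemize}
We will twice use the inequality
\begin{equation}\label{eq:round}
d^2-2\eta d\ge d^2/2\qquad\text{for } d\in\mathbb Z,\ 0\le\eta\le 1/4 .
\end{equation}
The next lemma turns periodic tests into a lower bound on switching costs.

\begin{lemma}\label{lem:charge}
Let $v,v^1,\dots,v^m$ be vectors. Suppose that for each coordinate $i$ there is a divisor $p_i$ of $m$ such that $v^t_i=v_i$ whenever $p_i\mid t$. Then
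\[
|\{t: v^t\ne v\}|\le\sum_{t=1}^{m-1}\ \sum_{i:\,v^t_i\ne v^{t+1}_i}p_i .
\]
\end{lemma}
\begin{proof}
A maximal interval of indices $t$ with $v_i^t\ne v_i$ has fewer than $p_i$ elements and does not contain $m$. Charge it to the change of coordinate $i$ that follows it.
\end{proof}

\section{Outer Graph}\label{sec:outer}

A \emph{labelled graph} is a layered directed graph, possibly with parallel arcs, in which each arc has a label $(x,y)\in\mathbb Z^2$. For real $\theta$, the \emph{$\theta$-cost} $\cost_\theta(\pi)$ of a directed path $\pi$ is the sum of $y-\theta x$ over its arcs. A \emph{block of scale $S$}, for an integer $S\ge1$, is a labelled graph with $2^D-1$ layers of arcs whose labels satisfy
\[
|x|=O(SR^D),\qquad |y|=O(SR^{2D+1}).
\]
Put $B=2^{D+4}K$ and $\gamma_i=B^{i+1}$. For $c\in[K]^D$ let $\alpha(c)=\sum_i\gamma_ic_i$. Note that $\gamma_i\ge R^{i+1}$ and $\alpha(c)=O(R^{D+1})$.

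\begin{theorem}[Properties of Outer Graph]\label{thm:outer}
There are labelled graphs $C_1,\dots,C_k$, called \emph{connectors}. Each is a concatenation of four blocks, with inputs indexed by $[2K]^D$ and outputs indexed by $[K]^D$. For all $c,z\in[K]^D$ there are a number $\theta\in[\alpha(c),\alpha(c)+1]$ and, in each $C_\tau$, a \emph{canonical path} from input $z+c$ to output $z$. They have the following properties.
\begin{enumerate}
\item The sum of the scales of all $4k$ blocks is $\lesssim kq^{1/2}$. The sum, over all arcs, of the scale of the block containing the arc is $O(kR^{D+4})$.
\item The canonical path has minimum $\theta$-cost among all input--output paths of $C_\tau$.
\item Every input--output path of $C_\tau$ of minimum $\theta$-cost has the same sum of labels as the canonical path. It leads from input $\hat z+c$ to output $\hat z$, for some $\hat z$ such that $\hat z_i=z_i$ whenever $P_i\mid\tau$.
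\item In each block, the $\theta$-cost of the canonical path exceeds that of any path crossing the block by at most $O(R^{2D})$.
\end{enumerate}
\end{theorem}

\subsection{The Decoder}

\begin{lemma}[Decoder]\label{lem:decoder}
There is a block of scale $1$ with one start node, one end node and $O(R^2)$ arcs, as follows. Each arc carries a digit in $[K]$, and $D$ distinct layers are designated as the \emph{reading layers} $0,\dots,D-1$. A start--end path \emph{reads} $c'\in[K]^D$ if its arc in reading layer $i$ carries $c'_i$ for all $i$. For each $c\in[K]^D$ there is a path $\pi_c$ that reads $c$ and has the following property. If $\theta\in[\alpha(c),\alpha(c)+1]$ and a path $\pi\ne\pi_c$ reads $c'$, then its \emph{regret}
\[
\reg(\pi):=\cost_\theta(\pi)-\cost_\theta(\pi_c)
\]
is positive and is at least $2\sum_i\gamma_i|c'_i-c_i|$.
\end{lemma}

\begin{proof}
\emph{Construction.} Let $W_D$ be the empty word, and let $W_i$ be the concatenation $W_{i+1}\,i\,W_{i+1}$. For $j\ge i$, let $p(j)$ be the first position of $W_i$ that holds the letter $j$. All earlier positions hold larger letters.

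A \emph{run} $e$ of $W_i$ assigns a digit $e_p\in[K]$ to each position $p$. Write $|e|=\sum_pe_p$. Given an initial counter value $r\ge0$, let $r_p=r+\sum_{p'<p}e_{p'}$. We consider pairs $(r,e)$ with $r+|e|\le\bar r:=2^DK$; note that $B=16\bar r$. Define
\[
\Gamma_i(r,e)=\sum_{j\ge i}\gamma_j\,e_{p(j)}\,r_{p(j)} .
\]
Put $\Psi_D=0$. Split a run of $W_i$ as $e=(e',g,e'')$, where $g$ is the digit at the letter $i$. With $r'=r+|e'|+g$, define
\begin{align*}
\Psi_i(r,e)={}&B\bigl(\Psi_{i+1}(r,e')+\Psi_{i+1}(r',e'')\bigr)+\gamma_ig^2\\
&+2\bigl[\Gamma_{i+1}(r',e'')-\Gamma_{i+1}(r,e')-\theta(r'-r)\bigr].
\end{align*}
Unfolding the recursion gives $4\Psi_0(0,e)=\sum_p(y_p-\theta x_p)$, where $x_p,y_p$ are integers that depend only on $(p,r_p,e_p)$. Each level contributes $O(R)$ to $x_p$ and $O(R^{D+2})$ to $y_p$, and is then multiplied by at most $B^{D-1}$. Hence $|x_p|=O(R^D)$ and $|y_p|=O(R^{2D+1})$.

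The decoder has the nodes $(p,r)$ reachable from the start node $(1,0)$. For each position $p$ of $W_0$ and each digit $g$, it has an arc from $(p,r)$ to $(p+1,r+g)$ that carries $g$ and the label just described. The nodes of the last layer are merged into the end node. Paths correspond to runs of $W_0$. Reading layer $j$ is layer $p(j)$. The path $\pi_c$ is the run $e^*$ that assigns $c_j$ to every occurrence of each letter $j$.

\emph{Analysis.} Fix $c$ and $\theta$, and write $e^*$ also for the corresponding run of any $W_i$. Let $\alpha_i=\sum_{j\ge i}\gamma_jc_j$. Then
\[
0\le\theta-\alpha_i\le 1+(K-1)(B+\dots+B^i)\le KB^i\le\gamma_i/4 .
\]
Let $\Delta(e)=\sum_p\gamma_{j(p)}|e_p-e^*_p|$, where $j(p)$ is the letter at position $p$. We show by downward induction that there is a number $\psi_i$, independent of $r$ and $e$, such that
\begin{equation}\label{eq:decoder}
\Psi_i(r,e)\ge\psi_i+\Delta(e)/2,\qquad\text{with equality if }e=e^*.
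\end{equation}
The case $i=0$ proves the lemma, and the case $i=D$ is trivial.

First we estimate $\Gamma_i$. Let $r_p^*$ be the counter values for $(r,e^*)$. The difference $\Gamma_i(r,e^*)-r\alpha_i$ does not depend on $r$. We have $e_pr_p-e_p^*r_p^*=(e_p-e_p^*)r_p+e_p^*(r_p-r_p^*)$. Also $\gamma_j|r_{p(j)}-r^*_{p(j)}|\le\Delta(e)$, because only letters larger than $j$ precede $p(j)$. Therefore
\[
|\Gamma_i(r,e)-\Gamma_i(r,e^*)|\le(\bar r+DK)\Delta(e)\le2\bar r\Delta(e).
\]

Now let $e=(e',g,e'')$ and $\Delta'=\Delta(e')+\Delta(e'')$. By this estimate, the square bracket in the definition of $\Psi_i$ is within $2\bar r\Delta'$ of $(|e'|+g)(\alpha_{i+1}-\theta)$. Let $s$ be the digit sum of $e^*$ on $W_{i+1}$. Then $\bigl||e'|-s\bigr|\cdot(\theta-\alpha_{i+1})\le\Delta(e')$, so the bracket is within $3\bar r\Delta'$ of $(s+g)(\alpha_{i+1}-\theta)$. Write $\theta-\alpha_{i+1}=\gamma_i(c_i+\eta)$, where $0\le\eta\le1/4$. The induction hypothesis gives
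\[
\Psi_i(r,e)\ge 2B\psi_{i+1}+2s(\alpha_{i+1}-\theta)+(B/2-6\bar r)\Delta'+\gamma_i\bigl(g^2-2g(c_i+\eta)\bigr),
\]
with equality if $\Delta'=0$. By \eqref{eq:round} with $d=g-c_i$, the last term exceeds its value at $g=c_i$ by at least $\gamma_i|g-c_i|/2$. Since $B/2-6\bar r\ge1/2$, this proves \eqref{eq:decoder}.
\end{proof}

\subsection{Convex Sets of Vectors}

For a string $p=(p_1,\dots,p_\nu)\in[K]^\nu$, let $\vartheta(p)=\sum_jp_jR^{-j}$. We need convex lattice polygons of the optimal size found by Jarn\'ik \cite{Jar26}, with slopes in prescribed intervals.

\begin{lemma}\label{lem:polygon}
For $1\le\nu\le D$ there are integer points $(x_p,y_p)$, $p\in[K]^\nu$, with $0\le y_p\le x_p=O(R^{3\nu/2})$ and the following property. If $0\le\vartheta-\vartheta(p)\le R^{-\nu}/4$, then $p'=p$ is the unique minimizer of $y_{p'}-\vartheta x_{p'}$.
\end{lemma}

\begin{proof}
The intervals $[\vartheta(p)+\frac12R^{-\nu},\vartheta(p)+\frac34R^{-\nu}]$ are disjoint subsets of $[0,1]$ of length $\eta=R^{-\nu}/4$. In the interval of $p$ choose a fraction $r_p/s_p$ with least denominator. Let $(x_p,y_p)$ be the sum of $(s_{p'},r_{p'})$ over all $p'$ with $\vartheta(p')<\vartheta(p)$. Passing from $p'$ to the next string changes $y-\vartheta x$ by $r_{p'}-\vartheta s_{p'}$. This is negative if $\vartheta(p')<\vartheta(p)$ and positive otherwise, which proves the minimization property.

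It remains to show $\sum_ps_p=O(\eta^{-3/2})$. This is a known estimate \cite{KM77}, and we include a proof. Suppose $s_p>m\ge1$. By Dirichlet's approximation theorem, the midpoint of the interval of $p$ is within $1/(sm)$ of a fraction $r/s\in[0,1]$ with $s\le m$. This fraction lies outside the interval. Hence $s<2/(\eta m)$, and the whole interval lies within $2/(sm)$ of $r/s$. These neighborhoods have total length at most
\[
\sum_{s<2/(\eta m)}(s+1)\frac{4}{sm}\le\frac{16}{\eta m^2}.
\]
So at most $\min\{1/\eta,\,16/(\eta m)^2\}$ strings have $s_p>m$. Summing over $m$ gives the estimate.
\end{proof}

\subsection{Construction of the Connectors}

Fix an ordering of the coordinates by nondecreasing period. In this subsection and the next, a vector $z\in[K]^D$ is read as a string in this order when we take prefixes or evaluate $\vartheta(z)$. The coordinates $i$ with $P_i\mid\tau$ form a prefix, of some length $\nu=\nu(\tau)\ge1$. The connector $C_\tau$ is a return block followed by three testing blocks.

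\paragraph{Return Block.}
The nodes are pairs $(v,z')$, where $v$ is a decoder node and $z'\in[2K]^D$. Each decoder arc is copied, with its label, for every $z'$. An arc with digit $g$ in reading layer $i$ subtracts $g$ from $z'_i$, and is omitted if the result is negative. All other arcs leave $z'$ unchanged. In the last layer we keep only the nodes with $z'\in[K]^D$. Thus a path from input $z'$ that reads $c'$ ends at $z'-c'$. This block has scale $1$.

\paragraph{Testing Graph.}
Write $z=(p,u)$, where $p$ is the prefix of length $\nu$. Take the points of Lemma~\ref{lem:polygon}, and write $x_p=j_pR^\nu+x'_p$ with $0\le x'_p<R^\nu$. The integer $j_p$ takes $O(R^{\nu/2})$ values. Form a labelled graph with three layers of arcs:
\begin{itemize}
\item an arc from $(p,u)$ to $(j_p,u)$ with label $(x'_p,y_p)$, for each $(p,u)$;
\item an arc from $(j,u)$ to $(j,u)$ with label $(2jR^\nu,0)$, for each $(j,u)$ that occurs;
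\item an arc from $(j_p,u)$ to $(p,u)$ with label $(x'_p,y_p)$, for each $(p,u)$.
\end{itemize}
Every path across this graph leads from some $(p,u)$ to some $(p',u)$, and its labels sum to $(x_p+x_{p'},\,y_p+y_{p'})$. Only the middle layer, which has few arcs, has large $x$-labels.

\paragraph{Testing Blocks.}
Each of the three layers becomes a block. The first and third have scale $S=R^\nu$. The second has a scale $S=\Theta(R^{3\nu/2})$ with $S\ge2\max_px_p$. So $0\le x\le S$ for every arc. We replace each arc, with label $(x,y)$, by a copy of the decoder, modified as follows:
\begin{itemize}
\item multiply all labels by $S$;
\item add $(x,y)$ to every label in the first layer;
\item add $(0,x\gamma_ig)$ to the label of every arc with digit $g$ in reading layer $i$.
\end{itemize}
The resulting labels satisfy the bounds required of a block of scale $S$.

\subsection{Properties of the Connectors}

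\begin{claim}\label{clm:periods}
If $R^t$ is the largest period dividing $\tau$, then $\nu(\tau)\le2+\min\{t,\,(2t+J)/3\}$.
\end{claim}
\begin{proof}
Write $a_+=\max\{a,0\}$ and
\[
\chi(t)=\min\{J,(t-3J)_+\}+\min\{4J,t/2\}+(t-8J)_+ .
\]
Count the coordinates with $P_i\le R^t$ in the three groups $i<J$, $i\in\cM$ and $i\ge5J$. Each count exceeds the corresponding term of $\chi(t)$ by at most $1$, and the first and third cannot both exceed it. So $\nu(\tau)\le2+\chi(t)$. The function $\chi$ is linear between the points $t=0,3J,4J,8J,10J$, where its values are $0,\frac32J,3J,5J,7J$. Both bounds hold at these points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
The scales of the blocks of $C_\tau$ sum to $O(R^{3\nu/2})$. The middle testing block has $O(R^{D+2-\nu/2})$ arcs, and the other blocks have $O(R^{D+2})$. So the arcs of $C_\tau$ have total scale $O(R^{D+2+\nu})$. There are $O(1)$ values of $t$ in Claim~\ref{clm:periods}, and each occurs for at most $k/R^t$ indices $\tau$. Hence $\sum_\tau R^{\nu(\tau)}=O(kR^2)$ and $\sum_\tau R^{3\nu(\tau)/2}=O(kR^3q^{1/2})$. This proves Property 1.

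Given $c$ and $z=(p,u)$, put $\vartheta=\vartheta(z)$ and $\theta=\alpha(c)+\vartheta$. Then $0\le\vartheta-\vartheta(p)\le R^{-\nu}/4$. The canonical path follows $\pi_c$ in every decoder, and it crosses the testing graph from $(p,u)$ to $(p,u)$.

Consider the decoder that replaces an arc with label $(x,y)$. A path $\pi$ through it that reads $c'$ has $\theta$-cost
\[
S\cost_\theta(\pi_c)+(y-\vartheta x)+\bigl[S\reg(\pi)+x(\alpha(c')-\alpha(c))\bigr],
\]
where $\cost_\theta$ and $\reg$ refer to the unmodified decoder. By Lemma~\ref{lem:decoder} and $0\le x\le S$, the bracket is at least $S\reg(\pi)/2$. It vanishes for $\pi=\pi_c$. Since $|y-\vartheta x|=O(R^{3D/2})$, Property 4 holds in the testing blocks. In the return block it is immediate from Lemma~\ref{lem:decoder}.

Now add up the four blocks. Up to a common constant, an input--output path that crosses the testing graph from $(p',\hat u)$ to $(p'',\hat u)$ costs at least $(y_{p'}-\vartheta x_{p'})+(y_{p''}-\vartheta x_{p''})$. Equality holds exactly when it follows $\pi_c$ in every decoder. By Lemma~\ref{lem:polygon}, the paths of minimum cost are those that follow $\pi_c$ throughout and have $p'=p''=p$. This proves Properties 2 and 3.
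\end{proof}

\section{Inner Graph $G_I$}\label{sec:inner}

Put $T=q^7$, $h=q^7/R^{12}$ and $N_I=Rq^{21}h=q^{28}/R^{11}$.

\begin{theorem}[Properties of Inner Graph]\label{thm:inner}
There is a graph $G_I$ with sources $\src(z)$, $z\in[K]^D$, and sinks $\snk(z')$, $z'\in[2K]^D$. For all $c,z\in[K]^D$ it contains a path $L(c,z)$ from $\src(z)$ to $\snk(z+c)$, called a \emph{line}, whose length $\ell_c\le q^{14}$ depends only on $c$. The following properties hold.
\begin{enumerate}
\item $G_I$ has $O(N_I)$ nodes. Each line has $T-1$ designated subpaths of length $h$, called \emph{segments}. The segments of all lines are pairwise edge-disjoint.
\item There are integer linear forms $\Lambda_0,\dots,\Lambda_{D-1}$ on $\mathbb Z^D$ with $|\Lambda_i|\le wR^{i+2}$ on $[2K]^D$, as follows. For $c\in[K]^D$ and a path $\pi$ from $\src(z)$ to $\snk(z')$, put
\[
\Lambda^c=\sum_ic_i\Lambda_i,\qquad\zeta=z'-z-c,\qquad \ex_c(\pi)=|\pi|-\ell_c-\Lambda^c(\zeta)+\tfrac12 .
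\]
Then $\ex_c(\pi)\ge0$, and $\ex_c(\pi)\gtrsim q^4P_i$ for every $i$ with $\zeta_i\ne0$.
\item If $\zeta=0$, then the number of segments of $L(c,z)$ not contained in $\pi$ is $\lesssim q^3\ex_c(\pi)$.
\end{enumerate}
\end{theorem}

We build $G_I$ from copies of the following variant of the Coppersmith--Elkin graph \cite{CE06}. Its proof is in Appendix~\ref{app:grid}. Given a function $\phi$ on nodes, the \emph{slack} of a path from $v$ to $v'$ is its length minus $(\phi(v')-\phi(v))$.

\begin{lemma}[Grid]\label{lem:grid}
There is a graph $F$ with $O(q^7h)$ nodes that contains edge-disjoint paths $\sigma(f,u)$ of length $h$, from $\sigma^-(f,u)$ to $\sigma^+(f,u)$, for $f\in[K]$ and $u\in[q^7]$. For each $f$ there is a function $\phi_f$ under which all paths have nonnegative slack, and:
\begin{enumerate}
\item[(a)] $\phi_f(\sigma^-(f,u))=\phi_f(\sigma^+(f,u))-h\in[0,\frac12]$.
\item[(b)] If $f'\ne f$, then $|\phi_f(\sigma^-(f',u))|$ and $|\phi_f(\sigma^+(f',u))-h|$ are at most $5(f-f')^2w/R$.
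\item[(c)] Every path from $\sigma^-(f,u)$ to $\sigma^+(f,u')$ other than $\sigma(f,u)$ has slack $\gtrsim1+|u-u'|$.
\end{enumerate}
For fixed $f$, the endpoints $\sigma^+(f,u)$ are distinct.
\end{lemma}

\subsection{Construction of $G_I$}

A line takes $T$ steps. In each step it moves along a wire to a new horizontal position, and between steps it crosses a grid. We call $c_{7J}$ the \emph{family} of $c$. Let $\cE=[7J]\setminus\cM$, and let $\lambda=w/(R^2q^3)=q^4/R^{23}$.

\paragraph{Levels.}
The \emph{level} $l(t)$ of a step $t\in\{1,\dots,T\}$ is the largest $l\ge 0$ with $q^3R^l\mid t$, or $0$ if there is none. There are $(1-1/R)R^{4J-l}$ steps of level $l$ for $1\le l<4J$, and $T$ is the only step of level $4J$. A step of level $l$ will depend on the $l$ highest middle digits of $c$, through
\[
s_l(c)=\sum_{j=1}^lc_{5J-j}R^{l-j}\qquad(\text{so } s_0=0).
\]

\paragraph{Shifts and Weights.}
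For $i<7J$, put $\rho_i=R^i\bigl(1+(1-1/R)\max\{0,i-J\}\bigr)$. Define the integers
\begin{align*}
\delta_t(c)&=q\,s_{l(t)}(c)+\mathbf 1_{t=T}\sum_{i\in\cE}\rho_ic_i, &
g_t&=1+16\max_c\delta_t(c),\\
\omega_t(c)&=\lambda R^{4J-l(t)}s_{l(t)}(c)^2+\mathbf 1_{t=T}\,\frac{w}{R^3}\sum_{i\in\cE}\rho_ic_i^2, &
\rho_{7J}&=\sum_tg_t .
\end{align*}
Write $\rho(z)=\sum_{i\in[D]}\rho_iz_i$.

\begin{claim}\label{clm:shifts}
For every $c$ of family $f$, we have $\sum_t(g_tf+\delta_t(c))=\rho(c)$ and $0\le\omega_t(c)\le wg_t/4$. Moreover, $\rho_i=\Theta(R^i)$ for all $i$, $\rho_{i+1}\ge R\rho_i$ for $i<7J$, and $\rho_J=q$ divides $\rho_i$ for $i\in\cM$.
\end{claim}
\begin{proof}
For $i=5J-j\in\cM$, the coefficient of $c_i$ in $\sum_t\delta_t(c)$ is
\[
q\sum_{t:\,l(t)\ge j}R^{l(t)-j}=qR^{4J-j}\bigl(1+(1-1/R)(4J-j)\bigr)=\rho_i .
\]
This gives the first identity. Comparing terms shows $\omega_t(c)\le w\delta_t(c)/R^2\le wg_t/4$. Every $\delta_t$ is maximized when all digits equal $K-1$, so $\rho_{7J}=T+16(K-1)\sum_{i<7J}\rho_i$. This is $\Theta(q^7)$ and at least $R\rho_{7J-1}$. The other statements are immediate from the definition of $\rho_i$.
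\end{proof}

\paragraph{Rows.}
Let $u(c)\in[q^7]$ be the number whose base-$R$ digits, starting from the \emph{least} significant, are $c_{5J-1},c_{5J-2},\dots,c_J$, followed by the digits $c_i$, $i\in\cE$, in a fixed order. The family and $u(c)$ together determine $c$.

\paragraph{Lines.}
Let $c$ have family $f$. The \emph{position} of $L(c,z)$ after $t$ steps is
\[
X_t=\rho(z)+\sum_{t'\le t}(g_{t'}f+\delta_{t'}(c)).
\]
The source $\src(z)$ has position $\rho(z)$ and the sink $\snk(z')$ has position $\rho(z')$. By Claim~\ref{clm:shifts}, $X_T=\rho(z+c)$.

For each $1\le t<T$ and each position $X$ taken by some line after $t$ steps, create a copy $F_{t,X}$ of $F$. The segments of $L(c,z)$ are the paths $\sigma(f,u(c))$ in the grids $F_{t,X_t}$. Join $\src(z)$, these segments in order, and $\snk(z+c)$ by $T$ new wires that belong to this line only. The wire for step $t$ has length
\[
w\bigl(g_t(R^2+f^2)+2f\delta_t(c)\bigr)+\omega_t(c).
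\]

\begin{proof}[Proof of Theorem~\ref{thm:inner}, Property 1]
Positions are integers of size $O(Rq^7)$, so the grids have $O(T\cdot Rq^7\cdot q^7h)=O(N_I)$ nodes. There are $O(R^2q^{14})$ lines, and the wires of each have total length $O(wR^2q^7)$. Since $w=h/R^9$, the wires also have $O(N_I)$ nodes, and $\ell_c\le q^{14}$. Two lines that use the same path of the same grid have the same $c$ and the same $\rho(z)$, so they are equal.
\end{proof}

\subsection{Properties of $G_I$}

Fix $c$, of family $f$, and a path $\pi$ from $\src(z)$ to $\snk(z')$. For a node $v$ of $F_{t,X}$, define the potential
\[
\Phi(v)=w(R^2-f^2)(g_1+\dots+g_t)+2wfX+(t-1)h+\phi_f(v).
\]
Use the same formula for sources, with $t=0$ and $\phi_f=h+\frac12$, and for sinks, with $t=T$ and $\phi_f=0$. Slack now refers to $\Phi$. Inside a grid it agrees with the slack of Lemma~\ref{lem:grid}. A traversal of a wire is \emph{good} if it is forward and the wire belongs to a line of family $f$. Otherwise it is \emph{bad}.

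\begin{claim}\label{clm:slack}
A good traversal of the step-$t$ wire of a line $L(c',\cdot)$ has slack at least $\omega_t(c')$. A bad traversal of a step-$t$ wire has slack at least $wg_t/2$. The line $L(c,z)$ has slack $\sum_t\omega_t(c)+\frac12$.
\end{claim}
\begin{proof}
Let the wire lead from $v$ to $v'$, let $c'$ have family $f'$, and put $\kappa=\phi_f(v')-\phi_f(v)+h$. Then
\[
\Phi(v')-\Phi(v)=wg_t(R^2-f^2)+2wf(g_tf'+\delta_t(c'))+\kappa,
\]
so the forward slack is
\[
w\bigl(g_t(f'-f)^2+2(f'-f)\delta_t(c')\bigr)+\omega_t(c')-\kappa .
\]
If $f'=f$, then by Lemma~\ref{lem:grid}(a) we have $-\frac12\le\kappa\le0$, and the values of $\kappa$ along a line sum to $-\frac12$. This gives the first and third statements. If $f'\ne f$, then $|\kappa|\le10(f-f')^2w/R$ by Lemma~\ref{lem:grid}(b). Since $\delta_t(c')\le g_t/16$, the forward slack is at least $wg_t/2$. In both cases $\Phi(v')\ge\Phi(v)$. So the backward slack is at least the length of the wire, which exceeds $wg_t/2$.
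\end{proof}

Let $b_t$ be the number of bad traversals of step-$t$ wires by $\pi$, and put $I=\sum_tb_tg_t$. Let $\Sigma\ge0$ be the total slack of $\pi$ inside grids. At each step, $\pi$ makes one more forward traversal than backward traversals. So if $b_t=0$, it uses exactly one step-$t$ wire; let $L(c^t,\cdot)$ be the line of that wire. If $b_t\ge1$, it uses at most $3b_t$ such wires; in this case define $c^t=c$. Put
\[
d_t=s_{l(t)}(c^t)-s_{l(t)}(c),\qquad a_i=c^T_i-c_i\quad(i\notin\cM),
\]
where $c^T$ is $c^t$ for $t=T$. Note that $a_{7J}=0$. The parts of $\zeta$ that the good traversals do not account for are
\[
\xi_*=\sum_{i\in\cM}\rho_i\zeta_i-q\sum_td_t,\qquad \xi_i=\rho_i(\zeta_i-a_i)\quad(i\notin\cM).
\]

\begin{claim}\label{clm:errors}
$|\xi_*|+\sum_{i\notin\cM}|\xi_i|\le3RI$.
\end{claim}
\begin{proof}
A step-$t$ wire changes the position by at most $Kg_t$. So the net change in position over all step-$t$ wires of $\pi$ is within $4Kb_tg_t$ of $g_tf+\delta_t(c^t)$. The total change is $\rho(z'-z)$. By Claim~\ref{clm:shifts},
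\[
\xi_*+\sum_{i\notin\cM}\xi_i=\rho(\zeta)-\sum_t(\delta_t(c^t)-\delta_t(c))
\]
has absolute value at most $RI$.

The terms on the left cannot cancel much. List them as $\xi_0,\dots,\xi_{J-1},\xi_*,\xi_{5J},\dots,\xi_{7J}$. If any is nonzero, let $\xi$ be the last nonzero one. It is a multiple of $\rho_j$, where $j$ is its index and we take $j=J$ for $\xi_*$. We have $|\xi_i|\le3K\rho_i$. We also have $|\xi_*|\le3K\sum_{i\in\cM}\rho_i$, since $q\sum_t\max_{c'}s_{l(t)}(c')=(K-1)\sum_{i\in\cM}\rho_i$. So the terms before $\xi$ have total absolute value at most $3K\rho_j/(R-1)\le|\xi|/2$. Hence $|\xi|/2\le RI$, and the sum of all absolute values is at most $\frac32|\xi|\le3RI$.
\end{proof}

Define the linear forms by
\[
\Lambda_{7J}(z)=2w\rho(z),\qquad
\Lambda_i(z)=\frac{2\lambda R^{i-J}}{q}\sum_{j\in\cM}\rho_jz_j\quad(i\in\cM),\qquad
\Lambda_i(z)=\frac{2w}{R^3}\rho_iz_i\quad(i\in\cE).
\]
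By Claim~\ref{clm:shifts} they have integer coefficients, and $|\Lambda_i|=O(wR^{i+1})\le wR^{i+2}$ on $[2K]^D$.

\begin{claim}\label{clm:excess}
$\displaystyle \ex_c(\pi)\ge\frac\lambda2\sum_tR^{4J-l(t)}d_t^2+\frac{w}{R^3}\sum_{i\in\cE}\rho_ia_i^2+\frac{wI}{8}+\Sigma .$
\end{claim}
\begin{proof}
By Claim~\ref{clm:slack} and $\omega_t(c)\le wg_t/4$, the slack of $\pi$ is at least $\sum_t\omega_t(c^t)+wI/4+\Sigma$. The potential rises by $2wf\rho(\zeta)$ more along $\pi$ than along $L(c,z)$. Hence
\begin{equation}\label{eq:length}
|\pi|-\ell_c+\tfrac12\ge2wf\rho(\zeta)+\sum_t(\omega_t(c^t)-\omega_t(c))+wI/4+\Sigma .
\end{equation}
Let $s=s_{4J}(c)=\sum_{i\in\cM}c_iR^{i-J}\le q^4/2$. For each $l$ we have $s=R^{4J-l}(s_l(c)+\eta)$ with $0\le\eta\le1/4$. Expanding the squares in $\omega_t$ and applying \eqref{eq:round} gives
\[
\sum_t(\omega_t(c^t)-\omega_t(c))\ge2\lambda s\sum_td_t+\frac\lambda2\sum_tR^{4J-l(t)}d_t^2+\frac{w}{R^3}\sum_{i\in\cE}\rho_i(2c_ia_i+a_i^2).
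\]
The linear terms here, together with $2wf\rho(\zeta)$, add up to
\[
\Lambda^c(\zeta)-\frac{2\lambda s}{q}\,\xi_*-\sum_{i\in\cE}\frac{2wc_i}{R^3}\,\xi_i .
\]
The coefficients $2\lambda s/q$ and $2wc_i/R^3$ are at most $w/R^2$. By Claim~\ref{clm:errors}, this expression is at least $\Lambda^c(\zeta)-3wI/R\ge\Lambda^c(\zeta)-wI/8$. Substitute into \eqref{eq:length}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}, Property 2]
Claim~\ref{clm:excess} shows $\ex_c(\pi)\ge0$. Suppose $\zeta_i\ne0$.

If $i\notin\cM$, then either $a_i\ne0$ (so $i\in\cE$), or $|\xi_i|\ge\rho_i$ and hence $I\ge\rho_i/(3R)$. In both cases $\ex_c(\pi)\gtrsim q^7R^i=q^4P_i$.

If $i\in\cM$, then $|\sum_{j\in\cM}\rho_j\zeta_j|\ge\rho_i/2$, because the last nonzero term is at least twice the sum of the others in absolute value. So $|\xi_*|\ge\rho_i/4$ or $|\sum_td_t|\ge\rho_i/(4q)$. In the first case $\ex_c(\pi)\gtrsim q^7R^i\ge q^2R^{2i}=q^4P_i$. In the second case, note that $d_t=0$ at level $0$ and that $\sum_{t:\,l(t)\ge1}R^{l(t)-4J}\le4J$. The Cauchy--Schwarz inequality gives
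\[
\ex_c(\pi)\ge\frac{\lambda}{8J}\Bigl(\sum_td_t\Bigr)^2\gtrsim q^2R^{2i}=q^4P_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}, Property 3]
A line has fewer than $q^7$ segments and $\lambda\gtrsim q^4$, so we may assume $\ex_c(\pi)<\lambda/2$. Then Claim~\ref{clm:excess} forces $I=0$, all $d_t=0$ and all $a_i=0$. So $\pi$ visits the same grids as $L(c,z)$. With $u_t=u(c^t)$, it crosses the $t$th grid from $\sigma^-(f,u_t)$ to $\sigma^+(f,u_{t+1})$.

Since $d_t=0$ and $a_i=0$, the $j$th least significant digit of $u_t$ agrees with that of $u(c)$ whenever $q^3R^{\min\{j,4J\}}$ divides $t$. All digits are below $R/8$. So if $u_t$ and $u_{t+1}$ differ in the $j$th digit, then $|u_t-u_{t+1}|\ge R^{j-1}/2$. Lemmas~\ref{lem:charge} and~\ref{lem:grid}(c) give
\[
|\{t:u_t\ne u(c)\}|\lesssim q^3\sum_t|u_t-u_{t+1}|\lesssim q^3\Sigma .
\]
If $u_t=u(c)$ but $\pi$ does not contain the $t$th segment, then $\pi$ has slack $\gtrsim1$ in the $t$th grid, again by Lemma~\ref{lem:grid}(c). The number of such $t$ is $\lesssim\Sigma$. Finally, $\Sigma\le\ex_c(\pi)$.
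\end{proof}

\section{Spanner Lower Bound Construction}

Put
\[
\mu=Rw,\qquad Q=R^{2D+2},\qquad\beta=\mu Q=q^{21}/R^{16}.
\]
We first chain inner graphs and connectors into a base graph, and then take many interleaved copies of it.

\paragraph{Base Graph.}
The base graph has a start node for each $z\in[K]^D$, followed by $k$ stages. Stage $\tau$ has four parts.
\begin{itemize}
\item An \emph{entry block} of scale $1$. For each $z\in[K]^D$, it has a decoder from output $z$ of $C_{\tau-1}$ (or start node $z$, if $\tau=1$) to $\src(z)$. An arc with digit $g$ in reading layer $i$ of this decoder has \emph{toll} $g\Lambda_i(z)$.
\item A copy of $G_I$.
\item An \emph{exit block} of scale $1$. For each $z'\in[2K]^D$, it has a decoder from $\snk(z')$ to input $z'$ of $C_\tau$. An arc with digit $g$ in reading layer $i$ of this decoder has toll $-g\Lambda_i(z')$.
\item The connector $C_\tau$.
\end{itemize}
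All other arcs have toll $0$. The tolls will cancel the term $\Lambda^c(\zeta)$ in Theorem~\ref{thm:inner}.

\paragraph{Obstacle Product Graph $G$.}
Let $A$ be the sum, over all layers of arcs in the base graph, of the largest $|x|$ in the layer. By Theorem~\ref{thm:outer}, $A\lesssim kq^{7.5}$. For every pair $(a,b)\in\{-2A,\dots,2A\}\times\mathbb Z_Q$, make a copy $(v,a,b)$ of each base node $v$, and copy the edges of the inner graphs. For an arc from $v$ to $v'$ with label $(x,y)$ in a block of scale $S$, join $(v,a,b)$ to $(v',a+x,b+y)$, whenever both exist, by an undirected wire of length
\[
S\beta+\mu y+\text{toll}.
\]
For $0\le\theta=O(R^{D+1})$, the bounds on the labels and on $\Lambda_i$ give
\begin{equation}\label{eq:small}
\mu|y|=O(S\beta/R),\qquad\mu\theta|x|=O(S\beta/R),\qquad|\text{toll}|=O(\beta/R).
\end{equation}
In particular, the wire length is a positive integer of size $\Theta(S\beta)$.

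\paragraph{Critical Paths $\Pi$.}
For $c,z\in[K]^D$, consider the following base path from start node $z$. In each stage it follows $\pi_c$ in the entry block, the line $L(c,z)$, then $\pi_c$ in the exit block, and then the canonical path for $(c,z)$ in the connector. For every $(a,b)$ with $|a|\le A$, this base path lifts to a path in $G$ that starts in copy $(a,b)$. These lifts form $\Pi$. The segments of a critical path are the $k(T-1)$ segments of its lines.

\begin{theorem}[Properties of Obstacle Product Graph]\label{thm:product}
The graph $G$ has $n\lesssim q^{83.5}$ nodes. The segments of all critical paths are pairwise edge-disjoint, and together they have $\Omega(Rn)$ edges.
\end{theorem}
\begin{proof}
For each $(a,b)$, the inner graphs have $O(kN_I)$ nodes. By Theorem~\ref{thm:outer}, the wires that leave copy $(a,b)$ have total length $O(kR^{D+4}\beta)=O(kN_I)$; this also covers the $O(kR^{D+2})$ arcs of the entry and exit blocks. Hence
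\[
n=O(AQkN_I)\lesssim kq^{7.5}\cdot q^{14}\cdot k\cdot q^{28}=q^{83.5}.
\]
Distinct lifts of the same base path never visit the same copy of an inner graph, and distinct base paths use distinct lines. So all segments are edge-disjoint. Their total length is $(2A+1)Q\cdot K^{2D}\cdot k(T-1)h=\Theta(R\cdot AQkN_I)$.
\end{proof}

\section{Spanner Lower Bound Analysis}

Fix a critical path $\pi^*\in\Pi$ with vectors $c,z$, and let $\theta$ be its parameter from Theorem~\ref{thm:outer}. Let $\pi$ be any path in $G$ with the same endpoints. Our goal is the following lemma.

\begin{lemma}\label{lem:obstacle}
If $m$ segments of $\pi^*$ are not contained in $\pi$, then $|\pi|-|\pi^*|+k/2\gtrsim m/q^3$.
\end{lemma}

The \emph{adjusted length} of a subpath is its length minus $\mu\theta$ times its change in the coordinate $a$. Let $\Delta_\tau$ be the total adjusted length of the parts of $\pi$ in stage $\tau$, minus that of $\pi^*$. The two paths have the same endpoints, so
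\[
|\pi|-|\pi^*|=\sum_\tau\Delta_\tau .
\]
The wires that come from one layer of arcs separate the endpoints, so $\pi$ traverses an odd number of them. Call a block \emph{clean} if this number is $1$ for each of its layers. Call a stage clean if all six of its blocks are clean.

\begin{claim}\label{clm:unclean}
If stage $\tau$ is not clean, then $\Delta_\tau\ge\beta$.
\end{claim}
\begin{proof}
By \eqref{eq:small}, a wire in a block of scale $S$ has adjusted length $(1\pm O(1/R))S\beta$ in either direction. In a block that is not clean, $\pi$ uses at least $2^D+1$ wires and $\pi^*$ uses $2^D-1$. Such a block contributes at least $(2-O(1/R))\beta$ to $\Delta_\tau$.

In a clean block, $\pi$ follows a directed path across the block. Its adjusted length is $(2^D-1)S\beta$, plus $\mu$ times its $\theta$-cost, plus its tolls. By Lemma~\ref{lem:decoder}, Property 4 of Theorem~\ref{thm:outer} and \eqref{eq:small}, the block contributes at least $-O(\beta/R)$. The inner graphs of the stage contribute at least $-\ell_c\ge-\beta/R$. Adding these bounds proves the claim.
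\end{proof}

In a clean stage $\tau$, the path $\pi$ crosses one entry decoder, one copy of $G_I$, one exit decoder and the connector, in this order. Let $\pi_\tau$ be its part in $G_I$. Let $\Xi_\tau$ be the total $\theta$-cost of its arcs in this stage, minus that of $\pi^*$.

\begin{claim}\label{clm:clean}
If stage $\tau$ is clean, then $\Xi_\tau\ge0$ and $\Delta_\tau\ge\mu\Xi_\tau/2+\ex_c(\pi_\tau)-\frac12$.
\end{claim}
\begin{proof}
Let $\pi_\tau$ lead from $\src(z_1)$ to $\snk(z_2)$, and put $\zeta=z_2-z_1-c$. Suppose $\pi$ reads $c'$ with regret $r'$ in the entry decoder, and $c''$ with regret $r''$ in the exit decoder. By Property 2 of Theorem~\ref{thm:outer}, $\Xi_\tau\ge r'+r''\ge0$.

The tolls of $\pi$ sum to $\Lambda^{c'}(z_1)-\Lambda^{c''}(z_2)$, and those of $\pi^*$ sum to $-\Lambda^c(c)$. We have $|\Lambda_i|\le\mu\gamma_i$ on $[2K]^D$. So by Lemma~\ref{lem:decoder}, replacing $c'$ and $c''$ by $c$ changes the tolls of $\pi$ by at most $\mu(r'+r'')/2$. Therefore
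\[
\Delta_\tau\ge\mu\Xi_\tau-\mu(r'+r'')/2-\Lambda^c(\zeta)+|\pi_\tau|-\ell_c\ge\mu\Xi_\tau/2+\ex_c(\pi_\tau)-\tfrac12 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:obstacle}]
Put $Z=|\pi|-|\pi^*|+k/2=\sum_\tau(\Delta_\tau+\frac12)$. By Claims~\ref{clm:unclean} and~\ref{clm:clean}, every summand is nonnegative. Since $m/q^3\le q^{21}\lesssim\beta$, we may assume $Z<\beta/2$. Then every stage is clean.

Now $\pi$ uses all arcs forward and has the same endpoints as $\pi^*$. So the two paths have the same sum of $x$-labels, and their sums of $y$-labels agree modulo $Q$. Hence $\sum_\tau\Xi_\tau$ is a nonnegative multiple of $Q$. By Claim~\ref{clm:clean} it is at most $2Z/\mu<Q$. Thus $\Xi_\tau=0$ for every $\tau$.

It follows that $\pi$ uses $\pi_c$ in every entry and exit block, and has minimum $\theta$-cost in every connector. Let $z^\tau$ be the output of $C_\tau$ that it uses, and let $z^0=z$. Property 3 of Theorem~\ref{thm:outer} shows three things:
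\begin{itemize}
\item $\pi$ visits the same copies of $G_I$ as $\pi^*$;
\item $\pi_\tau$ leads from $\src(z^{\tau-1})$ to $\snk(z^\tau+c)$;
\item $z^\tau_i=z_i$ whenever $P_i\mid\tau$.
\end{itemize}
If $z_i^\tau\ne z_i^{\tau-1}$, then $\ex_c(\pi_\tau)\gtrsim q^4P_i$ by Property 2 of Theorem~\ref{thm:inner}. Also $\sum_\tau\ex_c(\pi_\tau)\le Z$. By Lemma~\ref{lem:charge}, the number of stages with $z^{\tau-1}\ne z$ or $z^\tau\ne z$ is $\lesssim Z/q^4$. These stages hold $\lesssim q^3Z$ segments of $\pi^*$ in total. In every other stage, Property 3 of Theorem~\ref{thm:inner} shows that $\pi$ omits $\lesssim q^3\ex_c(\pi_\tau)$ segments of $\pi^*$. Altogether $m\lesssim q^3Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be a spanning subgraph of $G$ that contains at most half of the edges of the segments of critical paths. The segments are edge-disjoint and have equal length, so at least half of them are missing an edge in $H$. Hence some critical path $\pi^*$ has at least $k(T-1)/2$ segments that are not contained in $H$.

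Apply Lemma~\ref{lem:obstacle} to any path in $H$ between the endpoints of $\pi^*$. Their distance in $G$ is at most $|\pi^*|$. Together with Theorem~\ref{thm:product}, this gives an absolute constant $C$ such that
\[
\text{the additive error of }H\text{ is at least }R^{21J-C}-R^{17J}/2,\qquad\text{and}\qquad n\le R^{83.5J+C}.
\]
Since $21/83.5=42/167$, we can choose $J$ so large that the error is at least $n^{42/167-\eps}$ and $n\le R^{84J}$. Put $\delta=1/(100J)$. The segments have $\Omega(Rn)$ edges, which exceeds $2n^{1+\delta}$ for all large $K$. So the argument applies to every $H$ with at most $n^{1+\delta}$ edges. Letting $K$ grow gives the infinite family.
\end{proof}

\begin{thebibliography}{BHVWX24}
\small
\bibitem[AB17]{AB17} A. Abboud and G. Bodwin. The 4/3 additive spanner exponent is tight. \emph{J. ACM} 64(4), 2017.
\bibitem[ADDJS93]{ADDJS93} I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph, and J. Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.} 9, 1993.
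\bibitem[BH22]{BH22} G. Bodwin and G. Hoppenworth. New additive spanner lower bounds by an unlayered obstacle product. \emph{FOCS}, 2022. arXiv:2207.11832.
\bibitem[BH23]{BH23} G. Bodwin and G. Hoppenworth. Folklore sampling is optimal for exact hopsets: Confirming the $\sqrt n$ barrier. \emph{FOCS}, 2023. arXiv:2304.02193.
\bibitem[BHVWX24]{BHVWX24} G. Bodwin, G. Hoppenworth, V. Vassilevska Williams, N. Wein, and Z. Xu. Additive spanner lower bounds with optimal inner graph structure. \emph{ICALP}, 2024. arXiv:2404.18337.
\bibitem[BV15]{BV15} G. Bodwin and V. Vassilevska Williams. Very sparse additive spanners and emulators. \emph{ITCS}, 2015.
\bibitem[BV21]{BV21} G. Bodwin and V. Vassilevska Williams. Better distance preservers and additive spanners. \emph{ACM Trans. Algorithms} 17(4), 2021.
\bibitem[Car83]{Car83} P. Carstensen. \emph{The complexity of some problems in parametric linear and combinatorial programming}. PhD thesis, University of Michigan, 1983.
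\bibitem[CCTY26]{CCTY26} Y. Chen, Y. Chen, Z. Tan, and M. Yang. Improved bounds on distance preservers. arXiv:2611.05878, 2026.
\bibitem[CE06]{CE06} D. Coppersmith and M. Elkin. Sparse sourcewise and pairwise distance preservers. \emph{SIAM J. Discrete Math.} 20(2), 2006.
\bibitem[GR19]{GR19} K. Gajjar and J. Radhakrishnan. Parametric shortest paths in planar graphs. \emph{FOCS}, 2019. arXiv:1811.05115.
\bibitem[Hop24]{Hop24} G. Hoppenworth. Simple linear-size additive emulators. \emph{SOSA}, 2024. arXiv:2310.17886.
\bibitem[HP21]{HP21} S.-E. Huang and S. Pettie. Lower bounds on sparse spanners, emulators, and diameter-reducing shortcuts. \emph{SIAM J. Discrete Math.} 35(3), 2021.
\bibitem[Jar26]{Jar26} V. Jarn\'ik. \"Uber die Gitterpunkte auf konvexen Kurven. \emph{Math. Z.} 24, 1926.
\bibitem[KM77]{KM77} D. Kruyswijk and H. G. Meijer. On small denominators and Farey sequences. \emph{Indag. Math.} 39, 1977.
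\bibitem[Lu19]{Lu19} K. Lu. \emph{New methods for approximating shortest paths}. Thesis, MIT, 2019.
\bibitem[LVWX22]{LVWX22} K. Lu, V. Vassilevska Williams, N. Wein, and Z. Xu. Better lower bounds for shortcut sets and additive spanners via an improved alternation product. \emph{SODA}, 2022.
\bibitem[MS01]{MS01} K. Mulmuley and P. Shah. A lower bound for the shortest path problem. \emph{J. Comput. Syst. Sci.} 63(2), 2001.
\bibitem[Pet09]{Pet09} S. Pettie. Low distortion spanners. \emph{ACM Trans. Algorithms} 6(1), 2009.
\bibitem[TZ23]{TZ23} Z. Tan and T. Zhang. Almost-optimal sublinear additive spanners. \emph{STOC}, 2023. arXiv:2303.12768.
\bibitem[VXX24]{VXX24} V. Vassilevska Williams, Y. Xu, and Z. Xu. Simpler and higher lower bounds for shortcut sets. \emph{SODA}, 2024. arXiv:2310.12051.
\bibitem[Woo06]{Woo06} D. Woodruff. Lower bounds for additive spanners, emulators, and more. \emph{FOCS}, 2006.
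\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:grid}}\label{app:grid}

Put $N=q^7$ and $M=R^{11}$. Then $h=N/(MR)$ and $N/M^2=w/R\ge1$.

\paragraph{Construction.}
For $f\in[K]$, let $v_f=(f,M-f^2)\in\mathbb Z^2$. Write $u\in[N]$ as $u=aM/2+b$ with $0\le b<M/2$, so that $0\le a\le2N/M$. The path $\sigma(f,u)$ starts at $(a,\,b-2fa)$ and takes $h$ steps along $v_f$. For fixed $f$, these paths have distinct start points and distinct endpoints. Let $F$ be the union of all the paths. Its nodes lie in the box $[0,3N/M]\times[-Mh,\,M(h+1)]$, so there are $O(Nh)$ of them.

\paragraph{Potentials.}
Let $\phi_f(x,y)=(2fx+y)/(M+f^2)$. Then
\[
\phi_f(v_{f'})=1-\frac{(f-f')^2}{M+f^2}\in(0,1].
\]
So a step along $+v_f$ has slack $0$, and every other step has slack at least $1/(2M)$. Also
\[
\phi_f(\sigma^-(f',u))=\frac{2(f-f')a+b}{M+f^2}.
\]
For $f'=f$ this lies in $[0,\frac12)$, which proves (a). For $f'\ne f$, both quantities in (b) are at most
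\[
\frac{4|f-f'|N}{M^2}+\frac12+\frac{h(f-f')^2}{M}\le\frac{5(f-f')^2N}{M^2},
\]
which proves (b).

\paragraph{Disjointness.}
By (a), two start points of family $f$ cannot differ by a nonzero integer multiple of $v_f$. So the paths of one family are disjoint. Paths of different families use different edge vectors, so they are edge-disjoint.

\paragraph{Detours.}
Consider a path from $\sigma^-(f,u)$ to $\sigma^+(f,u')$ with $m$ steps other than $+v_f$. If $m=0$, the previous paragraph shows that $u=u'$ and the path is $\sigma(f,u)$. Suppose $m\ge1$, and let $\chi(x,y)=(M-f^2)x-fy$. Then $\chi(v_f)=0$ and $|\chi(v_{f'})|=|f'-f|(M+ff')\le2KM$. Also $\chi(\sigma^\pm(f,u))=(M+f^2)a-fb$. Writing $u'=a'M/2+b'$, we get
\[
M|a-a'|\le2KMm+KM/2 .
\]
Hence $1+|u-u'|\le(|a-a'|+1)M/2\le2KMm$. The slack of the path is at least
\[
\frac{m}{2M}\ge\frac{1+|u-u'|}{4KM^2}\ge\frac{1+|u-u'|}{R^{23}},
\]
which proves (c). \qed

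\end{document}
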